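\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frb}{\mathfrak b}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}

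\begin{document}
\title{Sharp bounds on symbolic powers in regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the containment $Q^{(hn)}\subseteq Q^n$ of Ein--Lazarsfeld--Smith, Hochster--Huneke and Ma--Schwede to $Q^{(hn)}\subseteq \m Q^n$, for primes of height $h\geq 2$ in any regular local ring $(R,\m)$. We then show that in no height can the exponent $hn$ be replaced by $hn-1$. In characteristic zero, we construct primes violating Harbourne's containment for all $h,n\geq 2$.
\end{abstract}

\maketitle

\section{Introduction}

The following theorem sharpens the uniform comparison between symbolic and ordinary powers, and shows that the symbolic exponent in it is best possible.

\begin{mainthm*}[Theorems \ref{thm.containment}, \ref{thm.sharp} and \ref{thm.charzero}]
Fix an integer $h\geq 2$.
\begin{enumerate}
\item[(a)] Let $(R,\m)$ be any regular local ring and let $Q$ be a prime of height $h$. Then
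\[
Q^{(hn)}\subseteq \m\, Q^n\qquad\text{for every } n\geq 1.
\]
\item[(b)] For every $n$ in an infinite arithmetic progression, there is a prime $Q$ of height $h$ in a polynomial ring over a finite field such that
\[
Q^{(hn-1)}\not\subseteq Q^n.
\]
If $h=2$, such primes exist for every $n\geq 2$, and they also exist over every field of characteristic zero.
\end{enumerate}
\end{mainthm*}

The containment $Q^{(hn)}\subseteq Q^n$ is due to Ein--Lazarsfeld--Smith \cite{ELS} for smooth complex varieties, to Hochster--Huneke \cite{HH02} for regular rings containing a field, and to Ma--Schwede \cite{MS} for regular rings with reduced formal fibers. Murayama removed the last hypothesis, see \cite{Mur}. One can try to go further by shrinking the right hand side or by enlarging the left hand side. We discuss these in turn.

\subsection{Shrinking the ordinary power}
In an arbitrary regular local ring, a factor of $\m$ was known at the cost of one more symbolic power: $Q^{(hn+1)}\subseteq\m Q^n$. This was proved in equal characteristic by Hochster--Huneke \cite{HH07} and Takagi--Yoshida \cite{TY}, extended to products of symbolic powers by Johnson \cite{Joh}, and proved in general by Murayama \cite[Theorem C]{Mur}. Theorem \ref{thm.containment} removes this cost, for arbitrary ideals and for Johnson's products. Its first case, $h=2$ and $n=1$, is the containment $Q^{(2)}\subseteq \m Q$ considered by Eisenbud--Mazur \cite{EM}; see \cite{HH07} for earlier work on their conjecture.

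The closest recent work is that of Bisui--H\`a--Mahato. They prove a strict valuative form of the uniform containment \cite[Theorem 1.4]{BHM}. For homogeneous radical ideals in a standard graded polynomial ring of characteristic zero, they also prove $I^{(hn)}\subseteq\m^nI^n$ \cite[Theorem 1.5]{BHM}, a step towards a conjecture of Harbourne--Huneke \cite{HaH}. In that setting their result is stronger than (a). It does not extend to regular local rings, where even $I^{(hn)}\subseteq \m^hI^n$ fails for every $n$ (Example \ref{ex.cube}). In particular, for $h=2$ the power of $\m$ in Theorem \ref{thm.containment} is optimal.

The proof of (a) extracts roots in a big Cohen--Macaulay algebra, following \cite{Mur} and a strategy sketched in \cite{HH02}. We then exchange a small power of the given element for a small power of another element of the ideal. A perturbation of the same kind is applied to Newton polyhedra in \cite[Lemma 3.5]{BHM}. Here it is used to detect minimal generators.

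\subsection{Lowering the symbolic exponent}
Bocci--Harbourne \cite{BH} showed that the slope $h$ cannot be decreased. This left open whether a constant can be subtracted, and Harbourne proposed the containment
\begin{equation}\label{eq.Harbourne}
I^{(hn-h+1)}\subseteq I^n
\end{equation}
for radical ideals whose minimal primes have height at most $h$. It holds for $n\gg0$, depending on $I$, by \cite[Theorem 1.2]{BHM}.

Dumnicki--Szemberg--Tutaj-Gasi\'nska \cite{DST} found a complex counterexample to \eqref{eq.Harbourne} with $h=n=2$. Harbourne--Seceleanu \cite{HS} found counterexamples in positive characteristic for various $h$ and $n$, including $h=2$ with infinitely many $n$. For $h\geq3$ there is room between $hn-h+1$ and $hn$, and to our knowledge it was not known whether $hn-1$ always suffices. Part (b) shows that it does not. The ideals of \cite{HS} define all but one of the $\bF_q$-points of $\bP^h$. Ours are obtained from their analogs in higher dimension, with points replaced by linear spaces of codimension $h$.

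The survey \cite[Section 4]{GS} records that all counterexamples to \eqref{eq.Harbourne} then known in characteristic zero had $n=2$, and that no prime counterexample was known. Using vector bundles we prove the following.

\begin{theorem*}[Theorem \ref{thm.charzero}, Corollary \ref{cor.even}]
Let $h,n\geq 2$. Then \eqref{eq.Harbourne} fails for the ideal of some finite subset of $\bP^h_{\bC}$, and for some prime of height $h$ in a polynomial ring over $\bC$. If $h$ is even, there is a radical ideal $I$ of pure height $h$ in a polynomial ring over $\bC$ with $I^{(hn-h/2)}\not\subseteq I^n$.
\end{theorem*}

For $h=n=2$, this gives a negative answer to Huneke's question whether $Q^{(3)}\subseteq Q^2$ for all height two primes of regular local rings. It also shows that the threshold in \cite[Theorem 1.2]{BHM} must depend on the ideal, even in $\bC[x_0,x_1,x_2]$.

For $h\geq 3$, we do not prove (b) for every $n$, nor in characteristic zero. See Section \ref{sec.questions}.

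\section{Roots in big Cohen--Macaulay algebras}

This section constructs the flat algebra in which the proof of (a) takes place. For an ideal $I$ of a Noetherian ring $R$ we write
\[
I^{(j)}=\bigcap_{\p\in\Ass(R/I)}(I^jR_\p\cap R),
\]
and we write $\overline{I}$ for the integral closure of $I$. We rely on one deep result.

\begin{theorem}\label{thm.BCM}
Let $S$ be a complete Noetherian local domain with perfect residue field. There is a balanced big Cohen--Macaulay $S$-algebra $B$ such that
\[
\overline{J^{h+j}}\subseteq J^{j+1}B
\]
for every ideal $J\subseteq S$ generated by at most $h$ elements and every $j\geq0$.
\end{theorem}

In equal characteristic this comes from \cite[Theorem 7.1]{HH95} and \cite[Theorem 7.14]{AS}. In mixed characteristic it is the combination of \cite[Theorem 4.2]{Hei}, \cite[Theorem 4.8]{Jia} and \cite[Proposition 4.1]{RG}. All cases are assembled in \cite[Section 2]{Mur}.

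\begin{setting}\label{set.local}
In this section and the next, $(R,\m)$ is a regular local ring, $I$ is a nonzero proper ideal, and $h\geq2$. We assume that for each $\p\in\Ass(R/I)$, the ideal $IR_\p$ has a reduction generated by at most $h$ elements. This holds if $I$ is radical and its minimal primes have height at most $h$.
\end{setting}

The next lemma is a version of the argument of \cite[Section 3]{Mur} for two elements.

\begin{lemma}\label{lem.roots}
Let $m,N\geq1$, $f\in I^{(m)}$ and $g\in I$. There are a flat local homomorphism $(R,\m)\to(B,\n)$ and elements $u,w\in B$ with $u^{mN}=f$ and $w^N=g$, such that
\[
u^aw^b\in I^{(j+1)}B\qquad\text{whenever } a,b,j\geq0 \text{ and } a+b=N(h+j).
\]
\end{lemma}

\begin{proof}
Choose a flat local map from $R$ to a complete regular local ring $A$ with perfect residue field. Choose the roots $u,w$ in an algebraic closure of the fraction field of $A$, and apply Theorem \ref{thm.BCM} to $S=A[u,w]$. The resulting algebra is a balanced big Cohen--Macaulay algebra over the regular ring $A$. It is therefore faithfully flat over $A$, and hence over $R$. Let $B$ be its localization at a maximal ideal containing $\m$.

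Fix $\p\in\Ass(R/I)$. Choose $J\subseteq I$, generated by at most $h$ elements, such that $JR_\p$ is a reduction of $IR_\p$. There is $c\in R\setminus\p$ with $cf\in\overline{J^m}$ and $cg\in\overline J$. The $mN$-th power of $c^{a+mb}u^aw^b$ is a multiple of
\[
(cf)^a(cg)^{mb}\in\overline{J^{m(a+b)}}=\overline{J^{mN(h+j)}}.
\]
Thus $c^{a+mb}u^aw^b$ is integral over $J^{h+j}S$, and so it lies in $J^{j+1}B$.

Put $\fra_\p=I^{j+1}R_\p\cap R$, which contains $J^{j+1}$. The element $c$ is a nonzerodivisor on $R/\fra_\p$, hence on $B/\fra_\p B$ by flatness. Therefore $u^aw^b\in\fra_\p B$. Flat extension commutes with finite intersections, so $u^aw^b\in I^{(j+1)}B$.
\end{proof}

Minimal generators can be recognized after passing to $B$.

\begin{lemma}\label{lem.generators}
Let $(R,\m)\to(B,\n)$ be flat and local, and let $\frb\subseteq R$ be an ideal.
\begin{enumerate}
\item $\n\frb B\cap R=\m\frb$.
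\item If $\phi\in\frb B\setminus\n\frb B$, there is a $B$-linear map $\Theta\colon\frb B\to B/\m B$ such that $\Theta(\phi)$ is a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
By faithful flatness, $\frb B=\frb\otimes_RB$ and $\frb B\cap R=\frb$. Hence
\[
\frb B/\n\frb B=(\frb/\m\frb)\otimes_{R/\m}B/\n.
\]
Since $\frb/\m\frb$ injects into this space, (1) follows. For (2), choose a basis of $\frb/\m\frb$. Some coordinate of the class of $\phi$ is nonzero. Let $\theta\colon\frb\to R/\m$ be that coordinate function, and take $\Theta=\theta\otimes_RB$.
\end{proof}

\section{The containment theorem}

We now prove part (a) of the Main Theorem, in the generality of \cite[Theorems B and C]{Mur}. Part (a) is the case $I=Q$ and $s_1=\dots=s_n=0$.

\begin{theorem}\label{thm.containment}
Let $(R,\m)$ be a regular local ring and let $I$ be a proper ideal. Let $h\geq2$ be at least the analytic spread of $IR_\p$ for every $\p\in\Ass(R/I)$. Then for all $n\geq1$ and $s_1,\dots,s_n\geq0$,
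\[
I^{(hn+s_1+\dots+s_n)}\subseteq\m\cdot\prod_{i=1}^nI^{(s_i+1)}.
\]
\end{theorem}

\begin{proof}
We may assume $I\neq0$. The faithfully flat extension $R\to R[t]_{\m R[t]}$ is compatible with associated primes, symbolic powers and analytic spreads, and it makes all residue fields infinite. By \cite[Proposition 8.3.7]{SH}, we may therefore assume that we are in Setting \ref{set.local}.

Put $m=hn+\sum s_i$ and $\frb_i=I^{(s_i+1)}$. Suppose that $f\in I^{(m)}$ does not lie in $\m\frb_1\cdots\frb_n$. We first show that
\begin{equation}\label{eq.divides}
f\text{ divides } g^m\text{ for every } g\in I.
\end{equation}
Fix $g\in I$ and $N\geq1$, and take $B,u,w$ from Lemma \ref{lem.roots}. With $a_i=N(h+s_i)$ we have $u^{a_i}\in\frb_iB$ and $f=u^{a_1}\cdots u^{a_n}$. If $u^{a_1}$ were in $\n\frb_1B$, Lemma \ref{lem.generators}(1) would give $f\in\m\frb_1\cdots\frb_n$. So Lemma \ref{lem.generators}(2) provides $\Theta\colon\frb_1B\to B/\m B$ with $\Theta(u^{a_1})$ a unit.

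By Lemma \ref{lem.roots}, the element $u^{a_1-1}w$ also lies in $\frb_1B$. Therefore
\[
w\,\Theta(u^{a_1})=\Theta(u^{a_1}w)=u\,\Theta(u^{a_1-1}w),
\]
and so $w\in uB+\m B$. For every $\ell\geq1$ it follows that
\[
g^{m(\ell+1)}=w^{mN\ell+mN}\in(u^{mN\ell}B+\m^{mN}B)\cap R=(f^\ell)+\m^{mN}.
\]
This statement takes place in $R$ and holds for every $N$. By Krull's intersection theorem, $f^\ell$ divides $g^{m(\ell+1)}$. Comparing prime factorizations in the UFD $R$ and letting $\ell\to\infty$, we obtain \eqref{eq.divides}.

Let $d$ be a greatest common divisor of the elements of $I$, and write $I=dI'$. By \eqref{eq.divides}, $f$ divides $d^m$, so $d^m\in I^{(m)}$. For each $\p\in\Ass(R/I)$ we get $d^m\in d^m(I')^mR_\p$. This forces $I'R_\p=R_\p$, and so $d\in IR_\p$. Hence $d\in I^{(1)}=I$, that is, $I=(d)$.

Now $I^{(j)}=(d^j)$ for all $j$, and $m>\sum(s_i+1)$ because $h\geq2$. Since $d\in\m$, we conclude that $f\in(d^m)\subseteq\m\frb_1\cdots\frb_n$. This contradicts the choice of $f$.
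\end{proof}

\section{Sharpness in every height}

This section proves the finite field statement in part (b) of the Main Theorem. Every non-containment in this paper is detected by restricting to a line.

\begin{setting}
Fix $h\geq2$, a prime power $q\geq h$, and a field $k\supseteq\bF_q$. For a finite-dimensional $\bF_q$-vector space $V$, let $S_V=k\otimes_{\bF_q}\Sym V$ and
\[
f_V(x)=\prod_{v\in V}(x-v)\in S_V[x].
\]
Now fix $V$ of dimension $r\geq h-1$. For each affine subspace $\Lambda\subseteq V$ of dimension $h-1$, the ideal $\p_\Lambda=(x-v: v\in\Lambda)$ is a linear prime of height $h$. Set
\[
I_V=\bigcap_\Lambda\p_\Lambda\subseteq S_V[x].
\]
For a linear subspace $U\subseteq V$ and $g\in S_V[x]$, let $g_U$ be the image of $g$ in $S_{V/U}[x]$.
\end{setting}

Each $\p_\Lambda$ contains $q^{h-1}$ of the factors of $f_V$, so
\begin{equation}\label{eq.mult}
f_V\in I_V^{(q^{h-1})}.
\end{equation}
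The polynomials $f_W$ are classical \cite{Dic}. They are $\bF_q$-linear in $x$, and
\begin{equation}\label{eq.Dickson}
f_{W\oplus\bF_qz}(x)=\prod_{c\in\bF_q}\big(f_W(x)-cf_W(z)\big)=f_W(x)^q-f_W(z)^{q-1}f_W(x).
\end{equation}
Both facts follow together by induction on $\dim W$.

The following lemma is the heart of the construction.

\begin{lemma}\label{lem.tower}
Let $g\in I_V$, and let $U\subseteq V$ be a linear subspace of dimension $h-1+l$, where $l\geq0$. Then $g_U$ is divisible by $f_{V/U}^{N_l}$, where
\[
N_l=hq^l-h+1.
\]
\end{lemma}

\begin{proof}
We use induction on $l$. If $l=0$, then $g\in\p_{v+U}$ for every $v\in V$. So every element of $V/U$ is a root of $g_U$, and $f_{V/U}$ divides $g_U$.

Assume the statement for $l$, put $N=N_l$, and let $\dim U=h+l$. Choose a basis $u_1,\dots,u_{h+l}$ of $U$ and a complement $W$, which we identify with $V/U$. Let $z$ be a new variable, and write
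\[
F=f_W(x),\qquad b=f_W(z)^{q-1}.
\]
For $\chi\in\bF_q^h$, define an $S_W[x]$-algebra map $\pi_\chi\colon S_V[x]\to S_W[x,z]$ by sending $u_i$ to $\chi_iz$ for $i\leq h$, and to $0$ for $i>h$. Then $\pi_0(g)=g_U$.

If $\chi\neq0$, then $\pi_\chi$ is induced by a surjection $V\to W\oplus\bF_qz$ whose kernel has dimension $h-1+l$. By the induction hypothesis and \eqref{eq.Dickson},
\begin{equation}\label{eq.each}
(F^q-bF)^N\text{ divides }\pi_\chi(g)\quad\text{for every }\chi\neq0.
\end{equation}

We now sum over $\chi$, as in the proof of the Chevalley--Warning theorem. The coefficient of $z^i$ in $\pi_\chi(g)$ is a form of degree $i$ in $\chi$, with coefficients in $S_W[x]$. A monomial in $\chi_1,\dots,\chi_h$ of degree less than $h(q-1)$ has some exponent less than $q-1$, so its sum over $\bF_q^h$ is zero. Hence
\begin{equation}\label{eq.sum}
\sum_{\chi\in\bF_q^h}\pi_\chi(g)\equiv0\pmod{z^{h(q-1)}}.
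\end{equation}
Let $K$ be the fraction field of $S_W$, and let $C=K[z]/(z^{h(q-1)})$. By \eqref{eq.each} and \eqref{eq.sum}, we can write $g_U=(F^q-bF)^NH$ with $H\in C\otimes_KK[x]$.

The polynomial $b$ vanishes to order exactly $q-1$ at $z=0$. So $b^h=0$ in $C$, while $1,b,\dots,b^{h-1}$ are linearly independent over $K$. In $C\otimes_KK(x)$ we have
\[
H=\frac{g_U}{F^{qN}}\big(1-bF^{1-q}\big)^{-N}
=\sum_{i=0}^{h-1}b^i\otimes\binom{N+i-1}{i}\frac{g_U}{F^{qN+i(q-1)}}.
\]
By linear independence, the coefficient of each $b^i$ lies in $K[x]$.

For $i=h-1$ the binomial coefficient is $\binom{hq^l-1}{h-1}$. If $l=0$, it equals $1$. If $l\geq1$, then $(1+T)^{hq^l-1}\equiv(1+T)^{-1}$ modulo $T^q$ in $k[[T]]$. Since $h-1<q$, the binomial coefficient equals $(-1)^{h-1}$ in $k$. In both cases it is nonzero.

Thus $F^{qN+(h-1)(q-1)}$ divides $g_U$ in $K[x]$, and also in $S_W[x]$ because $F$ is monic. Finally, $qN+(h-1)(q-1)=N_{l+1}$.
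\end{proof}

\begin{proposition}\label{prop.radical}
Let $m<hn$ be a positive multiple of $q^{h-1}$. If $q^{r-h+1}>n(h-1)$, then
\[
f_V^{m/q^{h-1}}\in I_V^{(m)}\setminus I_V^n.
\]
\end{proposition}

\begin{proof}
Membership in $I_V^{(m)}$ follows from \eqref{eq.mult}. Put $M=q^{r-h+1}$, and consider the map $S_V[x]\to k[x]$ that kills $V$. By Lemma \ref{lem.tower} with $U=V$, it sends $I_V^n$ into $(x^{n(hM-h+1)})$. It sends our element to $x^{mM}$. Since
\[
mM\leq hnM-M<n(hM-h+1),
\]
the element is not in $I_V^n$.
\end{proof}

To obtain a prime ideal, we use that the affine group of $V$ permutes the components of $I_V$ transitively.

\begin{theorem}\label{thm.sharp}
Let $h\geq2$, let $q\geq h$ be a prime power, and let $k\supseteq\bF_q$ be a field. If $n\geq1$ satisfies
\[
hn\equiv1\pmod{q^{h-1}},
\]
then there is a prime $Q$ of height $h$ in a polynomial ring over $k$ with $Q^{(hn-1)}\not\subseteq Q^n$.
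\end{theorem}

For any prime $q>h$, the congruence defines an infinite arithmetic progression. For $h=2$ and any $n\geq2$, it holds when $q$ is a prime factor of $2n-1$.

\begin{proof}
Put $m=hn-1$, choose $V$ as in Proposition \ref{prop.radical}, and let $f=f_V^{m/q^{h-1}}$. Let $G$ be the group of affine permutations of the $\bF_q$-affine space $\Omega=\{x-v:v\in V\}$. It acts on $R=S_V[x]$ by linear changes of variables. It fixes $f$ and permutes the primes $\p_\Lambda$ transitively.

Let $L$ be the fraction field of a second copy of $R$. Let $K\subseteq L$ be generated over $k$ by the coefficients of $\prod_{\omega\in\Omega}(T-\omega)=f_V(T)-f_V(x)$. Then $L$ is the splitting field of this separable polynomial over $K$. Every element of $G$ fixes $K$, and every $K$-automorphism of $L$ permutes $\Omega$ affinely. So $L/K$ is Galois with group $G$. By linearity of $f_V$, the field $K$ is generated by $r+1$ elements. This is also its transcendence degree, so $K=k(c_0,\dots,c_r)$ is a rational function field.

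Let $G$ act diagonally on $R_L=L\otimes_kR$, and let $I=I_VR_L$. By Galois descent, the space of linear forms of $R_L$ has an invariant $L$-basis $\xi_0,\dots,\xi_r$. The ring of invariants is then $R_K=K[\xi_0,\dots,\xi_r]$. Again by descent, $I=Q'R_L$ where $Q'=I\cap R_K$. By transitivity, $Q'=\p\cap R_K$ for any minimal prime $\p$ of $I$. Thus $Q'$ is a prime of height $h$.

We have $f\in R_K$ and $f\in(Q')^m(R_L)_\p$. As $(R_K)_{Q'}\to(R_L)_\p$ is faithfully flat, $f\in(Q')^{(m)}$. Proposition \ref{prop.radical}, applied over $L$, gives $f\notin I^n$, so $f\notin(Q')^n$.

Finally, $R_K$ is a localization of $k[c_0,\dots,c_r,\xi_0,\dots,\xi_r]$. Symbolic and ordinary powers commute with localization, so the contraction $Q$ of $Q'$ to this ring has the required properties.
\end{proof}

\section{Characteristic zero}

Our aim here is to disprove \eqref{eq.Harbourne} in characteristic zero for all $h,n\geq2$. We delete one point from the zero scheme of a section of a vector bundle. The two standard facts that we use are recalled in Appendix \ref{app}.

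\begin{setting}
Let $h\geq2$, let $K$ be a field of characteristic zero, and let $P=[1:0:\dots:0]\in\bP^h_K$. Define a vector bundle $E$ of rank $h$ by the exact sequence
\begin{equation}\label{eq.E}
0\to\cO(-h-1)\xrightarrow{(x_0^{h+1},\dots,x_h^{h+1})}\cO^{h+1}\to E\to0.
\end{equation}
Note that $\det E^\vee=\cO(-h-1)=\omega_{\bP^h}$.
\end{setting}

\begin{proposition}\label{prop.bundle}
Fix $m\geq1$, and let $t$ be sufficiently large in terms of $h$ and $m$. Let $\sigma$ be a section of $E(t)$ whose zero scheme $Z$ is finite, is reduced, and contains $P$. Let $I\subseteq K[x_0,\dots,x_h]$ be the ideal of $Z\setminus\{P\}$.
\begin{enumerate}
\item Every form in $I$ of degree at most $ht$ vanishes at $P$.
\item Some form in $I^{(m)}$ of degree $\delta=(m+h-1)t+1$ does not vanish at $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\omega_{\bP^h}\otimes\det E(t)=\cO(ht)$. So Lemma \ref{lem.CB} gives (1) in degree $ht$. Lower degrees follow on multiplying by a power of $x_0$.

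For (2), it suffices to show that $H^1(\cI_Z^m(\delta))=0$. Indeed, forms of degree $\delta$ then surject onto $H^0\big((\cO/\cI_Z^m)(\delta)\big)$. We can lift a section that is a unit at $P$ and is zero at the other points.

Lemma \ref{lem.BE} gives a resolution of $\cI_Z^m(\delta)$ with terms
\[
\mathcal F_i=L_i(E^\vee)\big(\delta-(m+i)t\big)=L_i(E^\vee)\big((h-1-i)t+1\big),\qquad0\leq i\leq h-1.
\]
It is enough to check that $H^{i+1}(\mathcal F_i)=0$ for each $i$. For $i\leq h-2$ this holds for $t\gg0$ by Serre vanishing. The bound on $t$ is independent of $K$ and $\sigma$, since the bundles $L_i(E^\vee)$ are defined over $\mathbb Q$ and do not involve $\sigma$.

The last term is $\mathcal F_{h-1}=\omega_{\bP^h}\otimes\Sym^{m-1}(E^\vee)(1)$. In characteristic zero, $\Sym^{m-1}(E^\vee)$ is dual to $\Sym^{m-1}E$. So $H^h(\mathcal F_{h-1})$ is dual to $H^0\big((\Sym^{m-1}E)(-1)\big)$. Taking symmetric powers in \eqref{eq.E} and twisting gives an exact sequence
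\[
0\to\cO(-h-2)^{\oplus a}\to\cO(-1)^{\oplus b}\to(\Sym^{m-1}E)(-1)\to0
\]
for some $a,b\geq0$. We have $H^0(\cO(-1))=0$, and $H^1(\cO(-h-2))=0$ because $h\geq2$. Hence $H^0\big((\Sym^{m-1}E)(-1)\big)=0$.
\end{proof}

\begin{theorem}\label{thm.charzero}
Let $k$ be a field of characteristic zero and let $h,n\geq2$. There is a prime $Q$ of height $h$ in a polynomial ring over $k$ such that
\[
Q^{(hn-h+1)}\not\subseteq Q^n.
\]
If $k$ is algebraically closed, the same non-containment holds for the ideal of some finite subset of $\bP^h_k$.
\end{theorem}

\begin{proof}
Put $m=hn-h+1$, and let $t$, $\sigma$ and $I$ be as in Proposition \ref{prop.bundle}. By (1), every form in $I^n$ of degree less than $n(ht+1)$ vanishes at $P$. By (2), $I^{(m)}$ contains a form of degree $hnt+1<n(ht+1)$ that does not. Thus $I^{(m)}\not\subseteq I^n$. It remains to produce suitable sections $\sigma$.

Let $\Sigma=H^0(\bP^h_k,E(t)\otimes\cI_P)$, viewed as an affine space. The sheaf $E(t)\otimes\cI_P$ is globally generated for $t\geq1$. So a general member of $\Sigma$ has a reduced isolated zero at $P$. For the same reason,
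\[
\Gamma=\{(\sigma,z)\in\Sigma\times(\bP^h\setminus\{P\}):\sigma(z)=0\}
\]
is a vector bundle over $\bP^h\setminus\{P\}$. It is therefore integral, and it has dimension $\dim\Sigma$.

Take $K=k(\Sigma)$ and let $\sigma$ be the generic section. Then $Z\setminus\{P\}$ is the generic fiber of $\Gamma\to\Sigma$, so it is empty or a single reduced closed point of $\bP^h_K$. Proposition \ref{prop.bundle} applies, and (1) shows that $1\notin I$. Hence $I$ is a prime of height $h$. Its contraction $Q$ to the polynomial ring $k[\Sigma][x_0,\dots,x_h]$ proves the first assertion.

In characteristic zero the map $\Gamma\to\Sigma$ is generically \'etale. If $k$ is algebraically closed, we may therefore take $K=k$ and a general $\sigma\in\Sigma$. This proves the second assertion.
\end{proof}

In even height we can get closer to $hn$. We imitate the star configurations of \cite{BH}, with hyperplanes replaced by copies of the height two example.

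\begin{corollary}\label{cor.even}
Let $h=2j\geq2$ and $n\geq2$. There is a radical ideal $I$ of pure height $h$ in a polynomial ring over $\bC$ such that $I^{(hn-j)}\not\subseteq I^n$.
\end{corollary}

\begin{proof}
Let $R_0=\bC[x_0,x_1,x_2]$, and let $\rho\colon R_0\to\bC[x_0]$ kill $x_1$ and $x_2$. The preceding proof gives an ideal of points $I_0\subseteq R_0$, an element $f_0\in I_0^{(2n-1)}$, and integers $e,\delta$ such that
\[
\rho(I_0)\subseteq(x_0^e),\qquad\rho(f_0)=x_0^\delta,\qquad\delta<ne.
\]
For $N\geq j$, let $R=R_0^{\otimes N}$, and let $I_i$ and $f_i$ come from the $i$-th factor. Set
\[
I=\bigcap_{|T|=j}\ \sum_{i\in T}I_i,\qquad f=f_1\cdots f_N,
\]
where $T$ runs over subsets of $\{1,\dots,N\}$. Then $I$ is radical. Each of its minimal primes is a sum $\sum_{i\in T}\p_i$, where $\p_i$ is a linear minimal prime of $I_i$. As $f_i\in\p_i^{2n-1}$, we get $f\in I^{(hn-j)}$.

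Choose a vector space decomposition $R_0=I_0\oplus C$. Then $R=\bigoplus_DR_D$, where $D$ runs over subsets of $\{1,\dots,N\}$ and $R_D$ has the tensor factor $I_0$ in the positions of $D$ and $C$ elsewhere. The ideal $\sum_{i\in T}I_i$ is the sum of those $R_D$ with $D\cap T\neq\emptyset$. So $I$ is the sum of those $R_D$ with $|D|\geq N-j+1$.

Applying $\rho$ to every factor gives a map $R\to\bC[x_0]$. It sends $I^n$ into $(x_0^{ne(N-j+1)})$ and $f$ to $x_0^{N\delta}$. For $N\gg0$ we have $N\delta<ne(N-j+1)$, so $f\notin I^n$.
\end{proof}

\section{An example}

The power of $\m$ in Theorem \ref{thm.containment} cannot be made to grow with $n$.

\begin{example}\label{ex.cube}
Fix $h\geq2$ and $n\geq1$, and put $m=hn$. Let $R=\bC[x,y_1,\dots,y_h]$ and $Y_i=y_i^m$. For each nonempty $T\subseteq\{1,\dots,h\}$, let
\[
\fra_T=(x-Y_i:i\in T)+(y_i:i\notin T),
\]
a complete intersection of height $h$. Let $I$ be the radical of $\bigcap_T\fra_T$. We claim that, after localizing at $\m=(x,y_1,\dots,y_h)$,
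\[
I^{(hn)}\not\subseteq\m^hI^n.
\]

First we show that $I\subseteq(x^h,y_1,\dots,y_h)$. Let $g\in I$. The ideal $I$ is stable under multiplying the $y_i$ by $m$-th roots of unity. Averaging over this group does not change the restriction of $g$ to the $x$-axis, so we may assume $g=G(x,Y_1,\dots,Y_h)$. Let $\mathbf 1_T$ be the indicator vector of $T$. Then $G(x,x\mathbf 1_T)=0$ for $T\neq\emptyset$, and so
\[
G(x,0)=\sum_{T\subseteq\{1,\dots,h\}}(-1)^{|T|}G(x,x\mathbf 1_T).
\]
The alternating sum kills every monomial that omits some $Y_i$. Hence $x^h$ divides $G(x,0)$.

Next we construct an element of $I^{(m)}$. Write $Y^T=\prod_{i\in T}Y_i$ and set $u_\emptyset=1$. By induction on $|T|\geq1$, choose $u_T\in\bC[Y_i:i\in T]$ of degree at most $m-1$ such that
\[
\sum_{D\subseteq T}Y^Du_D\in(1-Y_i:i\in T)^m.
\]
This is possible because $Y^T$ is a unit modulo the ideal on the right. The polynomial $\sum_DY^Du_D$, summed over all subsets $D$, has degree at most $m+h-1$ in the $Y_i$. Let $f(x,Y)$ be its homogenization to degree $m+h-1$. Then
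\[
f\in(x-Y_i:i\in T)^m+(Y_i:i\notin T)\subseteq\fra_T^m
\]
for every $T\neq\emptyset$, so $f\in I^{(m)}$.

Modulo $(y_1,\dots,y_h)$, the element $f$ becomes $x^{hn+h-1}$, while $\m^hI^n$ maps into $(x^{hn+h})$. This proves the claim.
\end{example}

\section{Further questions}\label{sec.questions}

For radical ideals of height two and each $n\geq2$, neither the symbolic exponent nor the power of $\m$ in $I^{(2n)}\subseteq\m I^n$ can be improved. In larger height, the following points are left open.

\begin{question}
Let $h\geq3$. Is there, for every $n\geq2$, a prime $Q$ of height $h$ in a regular ring with $Q^{(hn-1)}\not\subseteq Q^n$? Is there one in equal characteristic zero for some $n$?
\end{question}

\begin{question}
Let $h\geq3$. What is the largest $c$ such that $I^{(hn)}\subseteq\m^cI^n$ for all $n$, all regular local rings, and all radical ideals of pure height $h$? Theorem \ref{thm.containment} and Example \ref{ex.cube} give $1\leq c\leq h-1$.
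\end{question}

The ideal in Example \ref{ex.cube} is not homogeneous for the standard grading. It therefore says nothing about the containment $I^{(hn)}\subseteq\m^{(h-1)n}I^n$ that Harbourne--Huneke \cite{HaH} conjectured for points in projective space.

\appendix
\section{Zero schemes of sections}\label{app}

We collect two known facts for the reader's convenience. Let $\mathcal E$ be a vector bundle of rank $h$ on $X=\bP^h_K$. Let $\sigma$ be a section whose zero scheme $Z$ is finite and reduced. The first fact is the Cayley--Bacharach property of Griffiths--Harris \cite{GH}.

\begin{lemma}\label{lem.CB}
Let $P\in Z$ be a $K$-point. A global section of $\omega_X\otimes\det\mathcal E$ that vanishes on $Z\setminus\{P\}$ also vanishes at $P$.
\end{lemma}

\begin{proof}
The Koszul resolution $0\to\det\mathcal E^\vee\to\dots\to\mathcal E^\vee\to\cO_X\to\cO_Z\to0$ defines a class in $\Ext^h(\cO_Z,\det\mathcal E^\vee)$. This class generates the local $\Ext$ module at each point of $Z$. Its pullback along $\cO_X\to\cO_Z$ is zero.

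By Serre duality, the class is a linear functional on $H^0(\cO_Z\otimes\omega_X\otimes\det\mathcal E)$. This functional is nonzero on the one-dimensional summand at $P$, and it kills the image of $H^0(\omega_X\otimes\det\mathcal E)$. The lemma follows.
\end{proof}

Fix $m\geq1$. For a vector bundle $\mathcal F$ of rank $h$, let $L_i(\mathcal F)$ be the kernel of the Koszul map
\[
{\textstyle\bigwedge^i}\mathcal F\otimes\Sym^m\mathcal F\to{\textstyle\bigwedge^{i-1}}\mathcal F\otimes\Sym^{m+1}\mathcal F.
\]
Then $L_i(\mathcal F(-t))=L_i(\mathcal F)(-(m+i)t)$. By exactness of the Koszul complex of $\Sym\mathcal F$, we have $L_{h-1}(\mathcal F)\cong\det\mathcal F\otimes\Sym^{m-1}\mathcal F$.

\begin{lemma}[{Buchsbaum--Eisenbud \cite[Section 3]{BE}}]\label{lem.BE}
Contraction with $\sigma$ induces an exact sequence
\[
0\to L_{h-1}(\mathcal E^\vee)\to\dots\to L_1(\mathcal E^\vee)\to L_0(\mathcal E^\vee)\to\cI_Z^m\to0.
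\]
\end{lemma}

Near each point of $Z$ this is the resolution in \cite{BE} of a power of an ideal generated by a regular sequence, and away from $Z$ it is split exact locally. The maps do not depend on a choice of basis, so they glue.

\end{document}
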